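\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathcal D'}
\newcommand{\FL}{\mathcal FL}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\title{The KdV solution map has dense graph below $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $s<-1$. For every real $f\in H^s(\R)$ and every real distribution $U$ on $\R^2$, we construct real Schwartz solutions of the Korteweg--de Vries equation whose initial data converge to $f$ in $H^s$ and which converge to $U$ as distributions. One can also prescribe arbitrary $H^s$ limits at countably many other times. The same holds in $B^{-1}_{2,p}$ for $2<p<\infty$, although the equation is well-posed in $B^{-1}_{2,2}=H^{-1}$. We also prove ill-posedness in the endpoint Fourier--Lebesgue spaces $\FL^{-1/2-1/p,\,p}$, $2<p\le\infty$.
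\end{abstract}

\section{Introduction}

We consider the KdV equation on the line,
\begin{equation}\label{kdv}
q_t+q_{xxx}-6qq_x=0 .
\end{equation}
Solutions, data and distributions are real-valued. A \emph{Schwartz solution} is a solution in $C^\infty(\R;\mathcal S(\R))$. Let $\Pi_k$ be the sharp Fourier projection onto $\{2^k\le\langle\xi\rangle<2^{k+1}\}$. We use the norms
\[
\|f\|_{B^{-1}_{2,p}}=\Big(\sum_{k\ge0}\|\Pi_kf\|_{H^{-1}}^p\Big)^{1/p},
\qquad
\|f\|_{\FL^{s,p}}=\|\langle\xi\rangle^s\hat f\|_{L^p}.
\]

\subsection{Previous results}

Molinet \cite{M1} proved that for $s<-1$ there are arbitrarily small smooth data at which the solution map is discontinuous from $H^s(\R)$ to $\DD((0,T)\times\R)$. He treated the torus in \cite{M2}. The range of $s$ cannot be enlarged, because Killip and Vi\c san \cite{KV} proved global well-posedness in $H^{-1}$. To our knowledge, the strongest further results on the line are the following.

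\begin{itemize}
\item Carles \cite[Theorem 1.1]{C} proved norm inflation at the zero datum, on the line and on the torus. Given $s_1,s_2<-1$, $K>-s_2$ and $\delta>0$, there are smooth solutions $q_n$ and times $t_n\to0$ with $\|q_n(0)\|_{H^{s_1}}\to0$ and $\|q_n(t_n)\|_{H^\sigma}>1/\delta$ for all $\sigma\in[-K,s_2]$.
\item Chapouto, Correia and Ramos \cite[Theorem 1.1]{CCR} showed, for $2\le p\le\infty$, that there is no continuous flow on $\FL^{s,p}(\R)$ if $s<-\frac12-\frac1p$. They proved local well-posedness if $s>\max\{-\frac12-\frac1p,\,-1+\frac1{2p}\}$. Their theorem does not decide the existence of a continuous flow at $s=-\frac12-\frac1p$.
\end{itemize}

\subsection{New results}

These ill-posedness results exhibit particular bad sequences of solutions. We determine all possible limits: below $H^{-1}$ they satisfy no constraint at all.

\begin{theorem}\label{A}
Let $X=H^s(\R)$ with $s<-1$, or $X=B^{-1}_{2,p}(\R)$ with $2<p<\infty$. Let $t_1,t_2,\dots$ be finitely or countably many distinct times. For any $f_1,f_2,\ldots\in X$ and any $U\in\DD(\R^2)$ there are Schwartz solutions $q_n$ of \eqref{kdv} such that
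\[
q_n(t_i)\to f_i\ \text{ in $X$ for every $i$},\qquad q_n\to U\ \text{ in }\DD(\R^2).
\]
\end{theorem}

No relation between $U$ and the $f_i$ is assumed, and $U$ need not solve any equation. By \cite{KV}, the theorem is false for $X=H^{-1}=B^{-1}_{2,2}$, so the conditions $s<-1$ and $p>2$ are sharp.

\begin{theorem}\label{B}
Let $2<p\le\infty$ and $s\le-\frac12-\frac1p$. Let $X$ be the closure of $\mathcal S(\R)$ in $\FL^{s,p}(\R)$, which is the whole space if $p<\infty$. For any $f\in X$ and $U\in\DD(\R^2)$ there are Schwartz solutions $q_n$ with $q_n(0)\to f$ in $X$ and $q_n\to U$ in $\DD(\R^2)$.
\end{theorem}

Together with \cite{CCR}, this shows that for $3\le p\le\infty$, KdV is locally well-posed in $\FL^{s,p}(\R)$ if and only if $s>-\frac12-\frac1p$.

Both theorems rest on the following approximation theorem, in which the convergence is locally uniform in time. The topology of $C(\R;H^s_\loc)$ is given by the seminorms $\sup_{|t|\le T}\|\chi u(t)\|_{H^s}$, with $T>0$ and $\chi\in C_c^\infty(\R)$.

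\begin{theorem}\label{C}
For every $s<-2$, the Schwartz solutions of \eqref{kdv} are dense in $C(\R;H^s_\loc(\R))$.
\end{theorem}

The next corollary gives the direct comparison with \cite{M1} and \cite{C}.

\begin{corollary}\label{cor}
Let $X$ be as in Theorem \ref{A}.
\begin{enumerate}
\item For every $T>0$, the solution map on Schwartz data has dense graph in $X\times\DD((0,T)\times\R)$. No extension of it to $X$ has a point of continuity.
\item For every $t\ne0$, the map $q(0)\mapsto q(t)$ has dense graph in $X\times X$.
\item For every $f\in X$ and every countable set $E\subset\R\setminus\{0\}$, there are Schwartz solutions with $q_n(0)\to f$ in $X$ and $\|q_n(t)\|_{H^\sigma}\to\infty$ for all $t\in E$ and all $\sigma\in\R$.
\end{enumerate}
\end{corollary}

We do not treat the torus, and we do not claim that the exponent $-2$ in Theorem \ref{C} is optimal.

\subsection{Method and credits}

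For Theorem \ref{C} we use several dense trains of tall solitons with almost equal speeds. A constant background and one much faster train cancel both their mean and their common speed. Small displacements of the solitons then produce, in the weak limit, an arbitrary sum of travelling waves with speeds $1,\dots,g$. Such sums are dense. Studying a tau function through its dominant terms is an idea of Lax and Levermore \cite{LL}, and theta functions arise in this way in the work of Venakides \cite{V}. Equation \eqref{state} below is a discrete form of the soliton gas velocity equation of Zakharov \cite{Z} and El \cite{E}. We use no results from these four papers.

To prescribe time slices, we first add a positive profile $a^2$ at one time. The mechanism is Molinet's \cite{M1}: oscillations leave a positive defect under the Miura map. The same profile appears in the expansion of Carles \cite{C}. Lemma \ref{weak} combines Molinet's compactness argument with a weighted uniqueness argument in the spirit of \cite{GT}. We make the defect invisible at the other prescribed times by dividing it among many frequencies. Negative profiles come from very fast solitons, inserted by the classical Darboux transformation; see for example \cite{GSS}.

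\section{Classical facts}

We use the following standard results.

\smallskip\noindent
\textbf{(F1) Galilean invariance.} If $q$ solves \eqref{kdv}, so does $b+q(t,x+6bt)$ for every $b\in\R$.

\smallskip\noindent
\textbf{(F2) Multisolitons} \cite{H}. Put $A(k,k')=\big(\frac{k-k'}{k+k'}\big)^2$. Take finitely many distinct $k_\alpha>0$, weights $w_\alpha>0$, and $b\in\R$. Let
\begin{equation}\label{tau}
\tau=\sum_S\ \prod_{\alpha\in S}w_\alpha e^{k_\alpha(x+6bt)-k_\alpha^3t}\prod_{\{\alpha,\beta\}\subset S}A(k_\alpha,k_\beta),
\qquad Q=b-2\partial_x^2\log\tau .
\end{equation}
Here $S$ runs over all subsets of the index set, and the last product is over two-element subsets of $S$. For $b=0$, $Q$ is a Schwartz solution. By (F1), for every $b$ the function $Q$ solves \eqref{kdv} and $Q-b\in C^\infty(\R;\mathcal S)$. We call $Q$ a \emph{boosted multisoliton}.

\smallskip\noindent
\textbf{(F3) The Miura map} (\cite{Mi}, combined with (F1)). If a smooth function $u$ solves
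\begin{equation}\label{mkdv}
u_t=\partial_x(2u^3-6\kappa^2u-u_{xx}),
\end{equation}
then both functions $\pm u_x+u^2-\kappa^2$ solve \eqref{kdv}. For $u=\kappa+r$, equation \eqref{mkdv} becomes the Gardner equation
\begin{equation}\label{gardner}
r_t+r_{xxx}=\partial_x(6\kappa r^2+2r^3).
\end{equation}
Thus $\Phi_\kappa(r):=r_x+2\kappa r+r^2$ maps solutions of \eqref{gardner} to solutions of \eqref{kdv}.

\smallskip\noindent
\textbf{(F4) Schwartz data} \cite{K}. For both \eqref{kdv} and \eqref{gardner}, each real Schwartz datum gives a unique global Schwartz solution. Schwartz solutions of \eqref{kdv} conserve $\int q^2$ and $\int(q_x^2+2q^3)$.

\section{Proof of Theorem \ref{C}}

\begin{proposition}\label{gas}
Let $g\ge1$, $F_1,\dots,F_g\in C_c^\infty(\R)$, and $F(t,x)=\sum_{j=1}^gF_j(x-jt)$. There are boosted multisolitons $Q_K$ such that $Q_K\to-2\partial_x^2F$ in $C(\R;H^s_\loc)$ as $K\to\infty$, for every $s<-2$.
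\end{proposition}

\begin{proof}
Throughout, $K$ is a large integer. Constants may depend on $g$ and the $F_j$. Estimates involving $(t,x)$ are uniform on each fixed compact set.

\medskip\noindent\emph{Step 1: parameters.}
Set
\[
\ell=\log K,\qquad \lambda=K/\ell^2,\qquad \omega_j=2^{j/(g+1)}\quad(0\le j\le g),
\]
\[
k_0=\sigma K\ell^2,\qquad k_j=\sqrt{K^2+j}\quad(1\le j\le g).
\]
We choose $\sigma\in[\frac1{32},\frac18]$ at the end of this step. All estimates are uniform in $\sigma$.

Define a symmetric matrix $B=(B_{ij})_{0\le i,j\le g}$ as follows. For $i\ne j$ let $B_{ij}=-\log A(k_i,k_j)$. Determine the diagonal entries by
\begin{equation}\label{B1}
\lambda\sum_{i=0}^gB_{ji}\omega_i=k_j\qquad(0\le j\le g).
\end{equation}
For distinct $i,j\ge1$ we have $|k_i-k_j|\ge1/(3K)$, so $B_{ij}=O(\ell)$. Also $B_{0j}=4\artanh(k_j/k_0)=O(\ell^{-2})$ for $j\ge1$. Hence $B_{00}=\sigma\ell^4+O(1)$, and $B_{jj}=\ell^2/\omega_j+O(\ell)$ for $j\ge1$. Since $1\le\omega_j<2$, for large $K$ we have
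\begin{equation}\label{Bpos}
\tfrac13\ell^2|\xi|^2\le\xi\cdot B\xi\le\ell^4|\xi|^2\qquad(\xi\in\R^{g+1}).
\end{equation}
We may therefore define $\gamma_0,\dots,\gamma_g$ and $b$ by
\begin{equation}\label{B2}
\lambda\sum_{i=0}^gB_{ji}\omega_i\gamma_i=k_j^3\quad(0\le j\le g),\qquad b=2\lambda\sum_{j=0}^gk_j\omega_j .
\end{equation}
Combining \eqref{B1} and \eqref{B2} gives
\begin{equation}\label{state}
\gamma_j=k_j^2+\sum_{i\ne j}\eps_{ji}(\gamma_j-\gamma_i),\qquad
\eps_{ji}:=\frac{\lambda B_{ji}\omega_i}{k_j}=O(1/\ell).
\end{equation}
It follows that $\max_j|\gamma_j|\le2k_0^2$, and then that $\gamma_1-\gamma_0=-k_0^2(1+o(1))$.

For $j\ge1$, the series for $\artanh$ gives
\[
\eps_{j0}=\frac{4\lambda}{k_0}\sum_{n\ge0}\frac{(k_j^2/k_0^2)^n}{2n+1}.
\]
So $\eps_{10}=\frac{4\lambda}{k_0}(1+o(1))$ and $\eps_{j0}-\eps_{10}=O(\lambda/k_0^3)$. Let $\Delta=\max_{1\le j\le g}|\gamma_j-\gamma_1|$. Subtracting two of the equations \eqref{state}, we find for $1\le j\le g$ that
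\begin{align*}
\gamma_j-\gamma_1&=j-1+O(\Delta/\ell)+(\eps_{j0}-\eps_{10})(\gamma_1-\gamma_0)\\
&=j-1+O(\Delta/\ell)+O(\ell^{-4}).
\end{align*}
Thus $\Delta=O(1)$ and $\gamma_j-\gamma_1=j-1+o(1)$.

Since $\lambda k_0=\sigma K^2$, equation \eqref{state} now gives $\gamma_1=K^2(1-4\sigma+o(1))$, while $b=K^2(2\sigma+o(1))$. Therefore
\[
\gamma_1-6b-1=K^2(1-16\sigma+o(1)).
\]
For each large $K$, the left side is continuous in $\sigma$ and changes sign on $[\frac1{32},\frac18]$. Choose $\sigma$ so that it vanishes. Then
\begin{equation}\label{speeds}
\gamma_j-6b=j+o(1)\qquad(1\le j\le g).
\end{equation}

\medskip\noindent\emph{Step 2: the solitons.}
Let $M=K^4$ and $\eta=K^{-20}$. In \eqref{tau} we take the constant $b$ above and the distinct wave numbers
\[
k_{j,m}=k_j+m\eta\qquad(0\le j\le g,\ 1\le m\le2M).
\]
Put $F_0=0$, $\mathbf 1=(1,\dots,1)$, and
\[
E_j(n)=-\tfrac12B_{jj}n^2+M(B\mathbf 1)_j\,n+F_j\Big(\frac{n-M}{\lambda\omega_j}\Big).
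\]
For large $K$ we have $E_j(0)=0$ and $E_j''\le-\ell^2/4$. Define the weights $w_{j,m}>0$ by
\[
w_{j,m}\prod_{m'<m}A(k_{j,m'},k_{j,m})=e^{E_j(m)-E_j(m-1)}.
\]
This defines $\tau$ and $Q_K$.

For $0\le n\le 2M$ let
\[
Z_j(n)=\sum_{\substack{S\subset\{1,\dots,2M\}\\|S|=n}}\ \prod_{m\in S}w_{j,m}\prod_{\{m,m'\}\subset S}A(k_{j,m'},k_{j,m}).
\]
The term with $S=\{s_1<\dots<s_n\}$ equals
\[
\prod_{i=1}^n\Big[e^{E_j(s_i)-E_j(s_i-1)}\prod_{m'<s_i,\ m'\notin S}A(k_{j,m'},k_{j,s_i})^{-1}\Big].
\]
For $S=\{1,\dots,n\}$ this is $e^{E_j(n)}$. In general, the inner product has $s_i-i$ factors, each at most $(3k_0/\eta)^2\le K^{44}$. By concavity,
\[
E_j(s_i)-E_j(s_i-1)\le E_j(i)-E_j(i-1)-\tfrac14\ell^2(s_i-i).
\]
So the term is at most $e^{E_j(n)}\prod_i\delta^{s_i-i}$, where $\delta=K^{44}e^{-\ell^2/4}$. Summing over all nonnegative values of the $s_i-i$, and using $M\delta\to0$, we obtain
\begin{equation}\label{Zj}
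1\le Z_j(n)e^{-E_j(n)}\le(1-\delta)^{-2M}=1+o(1).
\end{equation}

In each term of \eqref{tau}, replace $k_{j,m}$ by $k_j$ in the exponentials, and also in the factors $A(k_{i,m'},k_{j,m})$ with $i\ne j$. There are $O(M)$ exponentials, and each exponent changes by $O(M\eta k_0^2)$. There are $O(M^2)$ such factors $A$, and each logarithm changes by $O(M\eta K)$. Hence each term changes by a factor $1+O(K^{-7})$. All terms are positive, so \eqref{Zj} gives
\[
\tau=(1+o(1))\sum_{n\in\{0,\dots,2M\}^{g+1}}\exp\Big(n\cdot\zeta+\sum_jE_j(n_j)-\sum_{i<j}B_{ij}n_in_j\Big),
\]
where $\zeta_j=k_j(x+6bt)-k_j^3t$.

Let $y=M\mathbf 1+B^{-1}\zeta$. By \eqref{B1} and \eqref{B2},
\begin{equation}\label{y}
y_j=M+\lambda\omega_j\big(x-(\gamma_j-6b)t\big)=M+O(K^3\ell^2).
\end{equation}
For $n\in\R^{g+1}$ put $G(n)=\sum_jF_j\big(\frac{n_j-M}{\lambda\omega_j}\big)$. The exponent above equals $n\cdot By-\frac12n\cdot Bn+G(n)$. Therefore
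\begin{equation}\label{tau2}
\tau=(1+o(1))\,e^{\frac12y\cdot By}\sum_{n\in\{0,\dots,2M\}^{g+1}}e^{-\frac12(n-y)\cdot B(n-y)+G(n)}.
\end{equation}

\medskip\noindent\emph{Step 3: the Gaussian sum.}
Define the $\Z^{g+1}$-periodic functions
\[
\vartheta(y)=\sum_{n\in\Z^{g+1}}e^{-\frac12(n-y)\cdot B(n-y)},\qquad P=\log\vartheta .
\]
By \eqref{Bpos}, the nearest lattice point alone gives $\vartheta\ge e^{-(g+1)\ell^4/8}$. Again by \eqref{Bpos}, for each fixed $d\ge0$,
\begin{equation}\label{tail}
\sum_{|n-y|>\ell^2}|n-y|^d\,e^{-\frac12(n-y)\cdot B(n-y)}\le C_de^{-\ell^6/12}=o(\vartheta(y))
\end{equation}
uniformly in $y\in\R^{g+1}$.

By \eqref{y}, all lattice points with $|n-y|\le\ell^2$ occur in \eqref{tau2}. For these points $G(n)=G(y)+O(\ell^2/\lambda)$. Also $G$ is bounded uniformly in $K$, and $G(y)=F(t,x)+o(1)$ by \eqref{speeds} and \eqref{y}. Consequently
\[
\log\tau=\tfrac12y\cdot By+P(y)+F(t,x)+R_K(t,x),
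\]
where $R_K\to0$ locally uniformly on $\R^2$.

Since $\partial_xy=\lambda\omega$, we have $\partial_x^2(\frac12y\cdot By)=\lambda^2\omega\cdot B\omega=b/2$. So the constant $b$ cancels exactly:
\begin{equation}\label{QK}
Q_K=-2\partial_x^2\big[F+R_K+P(y)-\widehat P(0)\big].
\end{equation}
Here $\widehat P(\nu)$, $\nu\in\Z^{g+1}$, are the Fourier coefficients of $P$.

\medskip\noindent\emph{Step 4: the oscillating term.}
A derivative of order $d$ of the $n$-th term of $\vartheta$ is bounded by $C_d\ell^{4d}(1+|n-y|)^d$ times that term. By \eqref{tail}, $|\partial^\alpha\vartheta|\le C_\alpha\ell^{6|\alpha|}\vartheta$. Hence $|\partial^\alpha P|\le C_\alpha\ell^{6|\alpha|}$ for $|\alpha|\ge1$, and
\[
|\widehat P(\nu)|\le C\ell^{12(g+1)}|\nu|^{-2g-2}\qquad(\nu\ne0).
\]
The polynomial $x^{g+1}-2$ is irreducible over $\mathbb Q$. So for $\nu\ne0$, the number $\nu\cdot\omega$ is a nonzero algebraic integer in $\mathbb Q(2^{1/(g+1)})$. Its norm has modulus at least $1$, and its images under the other $g$ embeddings are $O(|\nu|)$. Thus $|\nu\cdot\omega|\ge c|\nu|^{-g}$.

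Let $\chi\in C_c^\infty(\R)$ and $0<\eps\le1$. Then $\|\chi e^{i\xi x}\|_{H^{-\eps}}\le C_\chi|\xi|^{-\eps}$. Since $y(t,x)=y(t,0)+\lambda\omega x$, we get
\[
\sup_t\big\|\chi\,\big(P(y(t,\cdot))-\widehat P(0)\big)\big\|_{H^{-\eps}}
\le C_\chi\,\ell^{12(g+1)}\lambda^{-\eps}\sum_{\nu\in\Z^{g+1}\setminus\{0\}}|\nu|^{-g-2}\longrightarrow0 .
\]
The bracket in \eqref{QK} therefore tends to $F$ in $C(\R;H^{-\eps}_\loc)$ for every $\eps>0$. This proves the proposition.
\end{proof}

\begin{lemma}\label{cut}
Every boosted multisoliton is a limit of Schwartz solutions in $C(\R;L^2_\loc)$.
\end{lemma}

\begin{proof}
Write it as $b+W$. Take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $L\ge1$ put $b_L(x)=b\chi(x/L)$ and $\tilde q=b_L+W$. Then
\[
\tilde q_t+\tilde q_{xxx}-6\tilde q\tilde q_x=b_L'''-6b_Lb_L'-6\big((b_L-b)W\big)_x=:R_L,
\]
and $R_L\to0$ in $C([-T,T];L^2)$ as $L\to\infty$, for every $T$.

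Let $q_L$ be the Schwartz solution with datum $\tilde q(0)$, and let $e=q_L-\tilde q$. Integration by parts gives
\[
\frac12\frac d{dt}\int e^2=3\int\tilde q_xe^2-\int R_Le .
\]
On $[-T,T]\times\R$, $\tilde q_x$ is bounded independently of $L$. By Gronwall's inequality, $e\to0$ in $C([-T,T];L^2)$. Finally, $\tilde q=b+W$ on any given compact set once $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Polynomials in $(t,x)$ are dense in $C(\R;H^s_\loc)$, by mollification and the Weierstrass theorem. Each polynomial equals $-2\partial_x^2F$ for some polynomial $F$. Take $g>\deg F$. By the Vandermonde determinant, for each $d<g$ the powers $(x-jt)^d$, $1\le j\le g$, span the homogeneous polynomials of degree $d$. So $F=\sum_{j=1}^gF_j(x-jt)$ with polynomials $F_j$. Cutting off the $F_j$ outside a large interval does not change $F$ on a given compact set. Now apply Proposition \ref{gas} and Lemma \ref{cut}.
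\end{proof}

\section{Oscillating perturbations of a solution}

From now on we use the space
\[
Y=L^1_\loc(\R;H^{-3}_\loc(\R)),
\]
with a translation-invariant metric $\dist$ that defines its topology. Convergence in $Y$ implies convergence in $\DD(\R^2)$. We write $\|\cdot\|_p$ for the norm of $L^p(\R)$.

\begin{lemma}\label{ric}
For $\kappa\ne0$ the map $\Phi_\kappa$ is injective on $\mathcal S(\R)$. There is an absolute constant $C_0$ such that, if $f\in\mathcal S(\R)$ and $|\kappa|\ge C_0(1+\|f\|_{H^3})$, then $f=\Phi_\kappa(r)$ with $r\in\mathcal S(\R)$ and
\begin{equation}\label{ricb}
\|r\|_{H^3}\le\|f\|_{H^3}/|\kappa|,\qquad\|r'\|_1\le2\|f'\|_1/|\kappa| .
\end{equation}
\end{lemma}

\begin{proof}
If $\Phi_\kappa(r_1)=\Phi_\kappa(r_2)$, then $h=r_1-r_2$ solves $h'=-(2\kappa+r_1+r_2)h$. Unless $h=0$, it grows exponentially at one end of the line. This proves injectivity.

The operator $(\partial_x+2\kappa)^{-1}$ has norm at most $1/(2|\kappa|)$ on the algebra $H^3$. So for large $C_0$, the map $r\mapsto(\partial_x+2\kappa)^{-1}(f-r^2)$ is a contraction of the ball of radius $\|f\|_{H^3}/|\kappa|$. Its fixed point is smooth and satisfies $|r|\le|\kappa|/2$. The bounded functions $r$ and $r'$ solve
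\[
r'+(2\kappa+r)r=f,\qquad (r')'+(2\kappa+2r)r'=f'.
\]
Integrating factors give $|r|\le e^{-|\kappa x|}*|f|$ and $|r'|\le e^{-|\kappa x|}*|f'|$. The second bound gives the $L^1$ estimate. The first shows that $r$ decays rapidly, and the equation then shows the same for all its derivatives.
\end{proof}

Let $v$ be a Schwartz solution of \eqref{kdv} and let $|\kappa|$ be large. Solve \eqref{gardner} with datum $\Phi_\kappa^{-1}(v(0))$. By (F3) and (F4), the solution $r$ satisfies $\Phi_\kappa(r)=v$ at all times. We call $r$ the \emph{$\kappa$-lift} of $v$. By injectivity, \eqref{ricb} holds for $r(t)$ and $f=v(t)$ for all $|t|\le T$, once $|\kappa|$ is large in terms of $v$ and $T$.

\begin{lemma}\label{weak}
Fix $\kappa$. Let $r$ and $r_N=r+z_N$ be Schwartz solutions of \eqref{gardner}. Suppose that the $z_N(0)$ are supported in a fixed compact set and tend to $0$ weakly in $L^2$. Then, as $N\to\infty$:
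\begin{enumerate}
\item[(i)] $z_N\to0$ in $L^2_\loc(\R^2)$, and hence $\Phi_\kappa(r_N)\to\Phi_\kappa(r)$ in $Y$;
\item[(ii)] $\|z_N(t)\|_2^2-\|z_N(0)\|_2^2\to0$ for every $t$;
\item[(iii)] $z_N(t)\to0$ in $L^2_\loc(\R)$ for every $t\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{gardner} is invariant under $(t,x)\mapsto(-t,-x)$, so it suffices to study $z_N$ on $[0,T]$ for arbitrary $T>0$. Constants are independent of $N$. Put $\psi(x)=(1+x^2)^{-1}$.

\medskip\noindent\emph{Step 1: uniform bounds.}
The function $z=z_N$ solves
\begin{equation}\label{zeq}
z_t+z_{xxx}=\partial_x(\alpha z+\beta z^2+2z^3),\qquad\alpha=12\kappa r+6r^2,\quad\beta=6\kappa+6r .
\end{equation}
For a smooth weight $\phi(x)$ with bounded derivatives, integration by parts gives Kato's identity
\begin{equation}\label{kato}
\frac d{dt}\int\phi z^2=-\int\phi'D+\int\phi'''z^2+\int\phi\,\big(\alpha_xz^2+\tfrac23\beta_xz^3\big),
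\end{equation}
where $D=3z_x^2+3z^4+\frac43\beta z^3+\alpha z^2$. We have
\begin{equation}\label{Db}
z_x^2+z^4-Cz^2\le D\le C(z_x^2+z^4+z^2),\qquad|\alpha_x|+|\beta_x|\le C\psi .
\end{equation}

Apply \eqref{kato} first with $(r,z)$ replaced by $(0,r_N)$, so that the last integral vanishes. The weight $\phi=1$ shows that $\|r_N(t)\|_2$ is conserved. The weight $\phi=2+\arctan x+\log(1+e^x)$ then gives the following bound for $r_N$, and hence for $z_N$:
\begin{equation}\label{apr}
\sup_{0\le t\le T}\int(1+x_+)z_N^2+\int_0^T\!\!\int(\psi+1_{x>0})\big((\partial_xz_N)^2+z_N^4\big)\le C .
\end{equation}
On a bounded interval, $\|z\|_{L^6}^6\le C\|z\|_{L^2}^4\|z\|_{H^1}^2$. So $z_N$ is bounded in $L^6([0,T];L^6_\loc)$. By \eqref{zeq}, $\partial_tz_N$ is bounded in $L^2([0,T];H^{-2}_\loc)$.

By the Aubin--Lions and Arzel\`a--Ascoli theorems, every subsequence has a further subsequence that converges in $L^2([0,T];L^2_\loc)$ and in $C([0,T];H^{-1}_\loc)$. Its limit $z$ satisfies \eqref{apr} and the $L^6$ bound, solves \eqref{zeq} in distributions, and has $z(0)=0$.

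\medskip\noindent\emph{Step 2: the limit is zero.}
For $\chi\in C_c^\infty(\R)$, the function $w=\chi z\in L^2_tH^1_x$ satisfies $w(0)=0$ and
\[
w_t+w_{xxx}=f:=\chi\,\partial_x(\alpha z+\beta z^2+2z^3)+[\partial_x^3,\chi]z\in L^2_tH^{-1}_x .
\]
Mollifying in $x$ and passing to the limit gives $\|w(t)\|_2^2=2\int_0^t\langle f,w\rangle$. At a fixed time, $2\langle f,w\rangle$ equals the right side of \eqref{kato} with $\phi=\chi^2$. Indeed, this holds for smooth functions $z$, and both sides are continuous on $H^1_\loc$. So the time-integrated form of \eqref{kato} holds for the limit $z$ with $\phi=\chi^2$.

Choose $\chi_1\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$ and nondecreasing on $(-\infty,0]$. For $R\ge1$ put $\chi_R(x)=\chi_1(x/R)$, and take $\phi=\phi_0\chi_R^2$ with $\phi_0=2+\arctan x$. Then $\phi'=\psi\chi_R^2+\phi_0(\chi_R^2)'$, and $(\chi_R^2)'\ge0$ for $x<0$. By \eqref{Db} and Young's inequality, uniformly in $R$,
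\begin{align*}
-\int\psi\chi_R^2D&\le-\int\psi\chi_R^2z^4+C\|z\|_2^2,\\
-\int\phi_0(\chi_R^2)'D&\le\frac CR\int_{x>0}(z_x^2+z^4)+C\|z\|_2^2,\\
\int\phi'''z^2+\int\phi\,\big(\alpha_xz^2+\tfrac23\beta_xz^3\big)&\le\int\psi\chi_R^2z^4+C\|z\|_2^2 .
\end{align*}
Add these, integrate in time, and let $R\to\infty$ using \eqref{apr}. This gives $\|z(t)\|_2^2\le C\int_0^t\|z\|_2^2$, so $z=0$. Since the subsequence was arbitrary, (i) follows.

\medskip\noindent\emph{Step 3: fixed times.}
By (i) and the first bound in \eqref{apr}, $\int_0^T\!\int\psi z_N^2\to0$. The quartic bound in \eqref{apr} and the Cauchy--Schwarz inequality then give
\[
\eps_N:=\int_0^T\!\!\int\psi\,(z_N^2+|z_N|^3)\to0 .
\]
Now \eqref{kato} with $\phi=1$ proves (ii).

Let $\phi$ be any smooth nondecreasing function equal to $0$ near $-\infty$ and to $1$ near $+\infty$. By \eqref{kato} and \eqref{Db},
\[
\int\phi\,z_N(t)^2\le\int\phi\,z_N(t')^2+C_\phi\eps_N\qquad(0\le t'\le t\le T).
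\]
By (i) and the first bound in \eqref{apr}, $\int_0^T\!\int\phi z_N^2\to0$. Averaging over $t'\in[0,t]$ shows that $\int\phi\,z_N(t)^2\to0$ for $t>0$. This proves (iii).
\end{proof}

\begin{lemma}\label{freq}
In Lemma \ref{weak}, suppose that $z_N(0,x)=\sqrt2\,a(x)\cos Nx$ with $a\in C_c^\infty(\R)$. Then for every $t$ we have $\|z_N(t)\|_2\to\|a\|_2$ and $\|z_N(t)\|_{H^{-1}}\to0$.
\end{lemma}

\begin{proof}
Let $m=\|a\|_2^2$. By Lemma \ref{weak}(ii), $\|z_N(t)\|_2^2\to m$. Put $q_N=\Phi_\kappa(r_N)$. At time $0$, direct computation gives
\begin{equation}\label{qN}
\|q_N\|_2^2=N^2(m+o(1)),\qquad\|\partial_xq_N\|_2^2=N^4(m+o(1)).
\end{equation}
By (F4), the first relation holds at all times. Hence
\[
\Big|\int q_N^3\Big|\le\|q_N\|_2^{5/2}\|\partial_xq_N\|_2^{1/2}\le CN^{5/2}\|\partial_xq_N\|_2^{1/2}.
\]
Conservation of $\int(q_x^2+2q^3)$ now gives $\|\partial_xq_N\|_2=O(N^2)$. So the cubic term is $O(N^{7/2})$, and the second relation in \eqref{qN} also holds at all times.

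Since $\|r_N\|_2\le C$, we have $\|r_N\|_\infty\le C\|\partial_xr_N\|_2^{1/2}$. The identities
\[
\partial_xr_N=q_N-2\kappa r_N-r_N^2,\qquad\partial_x^2r_N=\partial_xq_N-2(\kappa+r_N)\partial_xr_N
\]
give, in turn,
\[
\|\partial_xr_N\|_2=O(N),\qquad\|\partial_xr_N-q_N\|_2=O(N^{1/2}),\qquad\|\partial_x^2r_N-\partial_xq_N\|_2=O(N^{3/2}).
\]
Thus $N^{-2j}\|\partial_x^jz_N(t)\|_2^2\to m$ for $j=0,1,2$. Therefore, at time $t$,
\[
\|z_N+N^{-2}\partial_x^2z_N\|_2^2=\|z_N\|_2^2-2N^{-2}\|\partial_xz_N\|_2^2+N^{-4}\|\partial_x^2z_N\|_2^2\to0 .
\]
It follows that $\|z_N\|_{H^{-1}}\le o(1)+N^{-2}\|\partial_xz_N\|_2\to0$.
\end{proof}

\section{Changing one time slice}

Fix distinct times $t_1,\dots,t_d$ and a space $X$ of one of the following two types.
\begin{itemize}
\item[(B)] $X=B^{-1}_{2,p}$ with $2<p<\infty$, and $d\ge1$ is arbitrary.
\item[(FL)] $X$ is the closure of $\mathcal S$ in $\FL^{-1/2-1/p,\,p}$ with $2<p\le\infty$, and $d=1$.
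\end{itemize}
In case (B), $\|f\|_X\le\|f\|_{H^{-1}}$. In both cases $C_c^\infty$ is dense in $X$ and $L^1$ embeds continuously in $X$. The map $x\mapsto\delta_x$ is bounded and continuous from $\R$ to $X$, and $f=\int f(x)\delta_x\,dx$ in $X$ for $f\in L^1$. In particular, the Dirac masses span a dense subspace of $X$.

\begin{proposition}\label{pos}
Let $v$ be a Schwartz solution, $a\in C_c^\infty(\R)$, and $1\le j\le d$. There is a sequence of Schwartz solutions that converges to $v$ in $Y$, and whose values at $t_i$ converge in $X$ to $v(t_i)+1_{i=j}\,a^2$ for each $i$.
\end{proposition}

\begin{proof}
By time translation, assume $t_j=0$. We first show how to add a fraction $1/J$ of the profile.

\medskip\noindent\emph{Claim.} There is $c>0$, depending only on $a$ and $X$, with the following property. For every Schwartz solution $\tilde v$ and every integer $J\ge1$, there are Schwartz solutions $q_N\to\tilde v$ in $Y$ with
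\[
q_N(t_i)-\tilde v(t_i)-1_{i=j}\,a^2/J=g_{N,i}+h_{N,i},
\]
where the Schwartz functions $g_{N,i}$ and $h_{N,i}$ satisfy:
\begin{itemize}
\item[(a)] $\limsup_N\|g_{N,i}\|_X\le cJ^{-1/2}$, and $\|\Pi_kg_{N,i}\|_X\to0$ for each $k$;
\item[(b)] $\limsup_N\|h_{N,i}\|_{H^{-1}}\le c/J$, and $h_{N,i}\rightharpoonup0$ in $H^{-1}$. In case (FL), $h_{N,i}=0$.
\end{itemize}

To prove the claim, fix a large $\kappa$ and let $r$ be the $\kappa$-lift of $\tilde v$. Let $r+z_N$ solve \eqref{gardner}, with $z_N(0)$ chosen below to satisfy the hypotheses of Lemma \ref{weak}. Put $q_N=\Phi_\kappa(r+z_N)$. Then $q_N\to\tilde v$ in $Y$, and
\begin{equation}\label{diff}
q_N-\tilde v=\big[\partial_xz_N+2(\kappa+r)z_N\big]+z_N^2 .
\end{equation}

In case (B), take $z_N(0)=\sqrt{2/J}\,a\cos Nx$. Let $g_{N,i}$ be the bracket in \eqref{diff} at time $t_i$, and let $h_{N,i}=z_N(t_i)^2-1_{i=j}\,a^2/J$. By Lemma \ref{freq}, at each $t_i$ we have $(\kappa+r)z_N\to0$ in $H^{-1}$, $\partial_xz_N\to0$ in $H^{-2}$, and
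\[
\limsup_N\|\partial_xz_N\|_{H^{-1}}\le J^{-1/2}\|a\|_2 .
\]
This proves (a). For $i=j$ we have $h_{N,j}=J^{-1}a^2\cos2Nx\to0$ in $H^{-1}$. For $i\ne j$ we have
\[
\|h_{N,i}\|_{H^{-1}}\le\|z_N(t_i)\|_2^2\to\|a\|_2^2/J,
\]
and $h_{N,i}\to0$ in distributions by Lemma \ref{weak}(iii). This proves (b).

In case (FL), take $z_N(0)=\sqrt{2/J}\,a\cos(Ne^x)$. For $\chi\in C_c^\infty$, van der Corput's lemma bounds the Fourier transform of $\chi\cos(Ne^x)$ by $C_\chi N^{-1/2}$. Outside a region $C_\chi^{-1}N\le|\xi|\le C_\chi N$, integration by parts bounds it by $C_\chi(N+|\xi|)^{-3}$. Hence
\[
\|\chi\cos(Ne^x)\|_X\le C_\chi N^{-1},\qquad\|\partial_x(\chi\cos(Ne^x))\|_X\le C_\chi ,
\]
and the Fourier transforms of both functions tend to $0$ locally uniformly. By \eqref{diff} we may take $h_{N,1}=0$ and
\[
g_{N,1}=\partial_xz_N(0)+2(\kappa+r(0))z_N(0)+J^{-1}a^2\cos(2Ne^x).
\]
The last two terms tend to $0$ in $X$, and the first satisfies (a). The claim is proved.

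\medskip
Let $f$ be a fixed Schwartz function. Splitting at frequency $2^k$, using (a), and letting $k\to\infty$ gives
\[
\limsup_N\|f+g_{N,i}\|_X\le\big(\|f\|_X^p+(cJ^{-1/2})^p\big)^{1/p},
\]
where the right side is a maximum if $p=\infty$. By (b),
\[
\limsup_N\|f+h_{N,i}\|_{H^{-1}}\le\big(\|f\|_{H^{-1}}^2+(c/J)^2\big)^{1/2}.
\]
Start from $v_0=v$. Apply the claim $J$ times, at step $n$ with $\tilde v=v_{n-1}$, and let $v_n=q_N$ for a sufficiently large $N$. By the last two inequalities and induction, for $1\le n\le J$ we can ensure that $\dist(v_n,v)\le n/J^2$ and
\[
v_n(t_i)-v(t_i)-1_{i=j}\,\frac nJa^2=G_{n,i}+H_{n,i},
\]
where
\[
\|G_{n,i}\|_X<2c\,n^{1/p}J^{-1/2},\qquad\|H_{n,i}\|_{H^{-1}}<2c\,n^{1/2}J^{-1},
\]
and $H_{n,i}=0$ in case (FL). Thus $\dist(v_J,v)\le1/J$ and
\[
\|v_J(t_i)-v(t_i)-1_{i=j}\,a^2\|_X\le2c\,\big(J^{1/p-1/2}+J^{-1/2}\big).
\]
Since $p>2$, the right side tends to $0$ as $J\to\infty$.
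\end{proof}

\begin{proposition}\label{neg}
Let $v$ be a Schwartz solution and $(t_0,x_0)\in\R^2$. For large $\kappa>0$ there are Schwartz solutions $w_\kappa=v-\mu_\kappa+e_\kappa$, with $\mu_\kappa\ge0$ and $\mu_\kappa(t)\in L^1$ for all $t$, such that as $\kappa\to\infty$,
\[
\sup_{|t|\le T}\|e_\kappa(t)\|_1\to0\ \text{ for all }T,\qquad
\mu_\kappa\to0\ \text{ in }L^1_\loc(\R^2),\qquad
\frac{\mu_\kappa(t_0)}{4\kappa}\to\delta_{x_0}\ \text{ in }X .
\]
In particular, $w_\kappa\to v$ in $Y$.
\end{proposition}

\begin{proof}
Let $r_\pm$ be the $(\pm\kappa)$-lifts of $v$, and put $u_\pm=\pm\kappa+r_\pm$. Both $u_\pm$ solve \eqref{mkdv}, and both satisfy $u_x+u^2=v+\kappa^2$. By \eqref{mkdv} there are smooth functions $\Psi_\pm>0$ on $\R^2$ with $\Psi_\pm(t_0,x_0)=1$ and
\[
\partial_x\log\Psi_\pm=u_\pm,\qquad\partial_t\log\Psi_\pm=2u_\pm^3-6\kappa^2u_\pm-\partial_x^2u_\pm .
\]
Whenever $u_x+u^2=v+\kappa^2$, we have
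\begin{equation}\label{flux}
2u^3-6\kappa^2u-u_{xx}=(2v-4\kappa^2)u-v_x .
\end{equation}
So $\Psi_\pm$ solve the linear system
\[
\Psi_{xx}=(v+\kappa^2)\Psi,\qquad\Psi_t=(2v-4\kappa^2)\Psi_x-v_x\Psi .
\]
Hence $\Psi=\Psi_++\Psi_->0$ solves it too. It follows that $u=\Psi_x/\Psi$ satisfies $u_x+u^2=v+\kappa^2$ and, by \eqref{flux}, solves \eqref{mkdv}. By (F3),
\[
w_\kappa:=-u_x+u^2-\kappa^2=v-2u_x
\]
solves \eqref{kdv}.

Let $\Theta=\frac12\log(\Psi_+/\Psi_-)$. Then $\Theta_x=\kappa+\frac12(r_+-r_-)$ and $u=\frac12(r_++r_-)+\Theta_x\tanh\Theta$. So $w_\kappa=v-\mu_\kappa+e_\kappa$ with
\[
\mu_\kappa=2\Theta_x^2\sech^2\Theta,\qquad
e_\kappa=-(r_++r_-)_x-(r_+-r_-)_x\tanh\Theta .
\]
For fixed $\kappa$, the function $\Theta-\kappa x$ and all its derivatives are bounded on each strip $|t|\le T$. Thus $w_\kappa$ is a Schwartz solution and $\mu_\kappa(t)\in L^1$.

Fix $T>|t_0|$. By \eqref{ricb}, for large $\kappa$ and uniformly for $|t|\le T$,
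\[
\|e_\kappa(t)\|_1=O(1/\kappa),\qquad\Theta_x=\kappa+O(1/\kappa),\qquad\Theta_t=-4\kappa^3+O(1/\kappa).
\]
For the last estimate we used
\[
2u_\pm^3-6\kappa^2u_\pm=\mp4\kappa^3\pm6\kappa r_\pm^2+2r_\pm^3 .
\]
Changing variables from $t$ to $\Theta$ gives $\int_{-T}^T\mu_\kappa(t,x)\,dt=O(1/\kappa)$ uniformly in $x$. So $\mu_\kappa\to0$ in $L^1_\loc(\R^2)$.

At $t=t_0$, change variables from $x$ to $\Theta$ and recall that $\Theta(t_0,x_0)=0$. The nonnegative function $\mu_\kappa(t_0)/(4\kappa)$ has integral tending to $1$, and its integral outside any neighbourhood of $x_0$ tends to $0$. Since $x\mapsto\delta_x$ is bounded and continuous into $X$, this function tends to $\delta_{x_0}$ in $X$.
\end{proof}

\section{Proofs of the main results}

\begin{proposition}\label{dense}
In cases (B) and (FL), the tuples $(v,v(t_1),\dots,v(t_d))$, with $v$ a Schwartz solution, are dense in $Y\times X^d$.
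\end{proposition}

\begin{proof}
Let $\Gamma$ be the closure of this set of tuples, and let
\[
\mathcal H=\{h\in X^d:\ \Gamma+(0,h)\subset\Gamma\}.
\]
The set $\mathcal H$ is closed and stable under addition. To show that $h\in\mathcal H$, it suffices to check that adding $(0,h)$ to the tuple of any Schwartz solution gives a point of $\Gamma$. Write $[f]_j\in X^d$ for the vector with $f$ in position $j$ and $0$ elsewhere.

By Proposition \ref{pos}, $[a^2]_j\in\mathcal H$ for all $a\in C_c^\infty$. Taking limits, $[\mu]_j\in\mathcal H$ for every nonnegative $\mu\in L^1$, and then $[c\delta_{x_0}]_j\in\mathcal H$ for all $c\ge0$ and $x_0\in\R$.

Now fix $c>0$, $x_0$, $j$ and a Schwartz solution $v$. Apply Proposition \ref{neg} with $t_0=t_j$. For $4\kappa>c$, the vector
\[
h_\kappa=\Big[\Big(1-\frac c{4\kappa}\Big)\mu_\kappa(t_j)\Big]_j+\sum_{i\ne j}[\mu_\kappa(t_i)]_i
\]
lies in $\mathcal H$. Adding $(0,h_\kappa)$ to the tuple of $w_\kappa$ shows that
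\[
\Big(w_\kappa,\ \big(v(t_i)+e_\kappa(t_i)\big)_{i=1}^d-\Big[\frac c{4\kappa}\mu_\kappa(t_j)\Big]_j\Big)\in\Gamma .
\]
As $\kappa\to\infty$, this point tends to the tuple of $v$ plus $(0,[-c\delta_{x_0}]_j)$. Hence $[-c\delta_{x_0}]_j\in\mathcal H$.

So $\mathcal H$ contains all vectors whose entries are real linear combinations of Dirac masses. These vectors are dense, so $\mathcal H=X^d$. Therefore $\Gamma\supset\{v\}\times X^d$ for every Schwartz solution $v$. By Theorem \ref{C} with $s=-3$, the Schwartz solutions are dense in $Y$. Thus $\Gamma=Y\times X^d$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The space $B^{-1}_{2,p}$ embeds continuously and densely in $H^s$ for $s<-1$. The space in (FL) embeds continuously and densely in each space of Theorem \ref{B} with the same $p$. So Proposition \ref{dense} holds for all the spaces in the two theorems, with $d=1$ for Theorem \ref{B}.

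Choose smooth functions $U_n\to U$ in $\DD(\R^2)$. By Proposition \ref{dense}, there is a Schwartz solution $q_n$ with $\dist(q_n,U_n)<1/n$ and $\|q_n(t_i)-f_i\|_X<1/n$ for all prescribed times $t_i$ with $i\le n$. For Theorem \ref{B} we take $t_1=0$ and $f_1=f$. Then $q_n-U_n\to0$ in $Y$, and hence $q_n\to U$ in $\DD(\R^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The density in (1) follows from Theorem \ref{A} with $t_1=0$, because test functions are dense in $\DD((0,T)\times\R)$. Using the same datum with two different limits $U$ rules out continuity at that datum. Statement (2) is the case $t_1=0$, $t_2=t$.

For (3), enumerate $E$ and fix a nonzero $\varphi\in C_c^\infty(\R)$. By Theorem \ref{A}, there is a Schwartz solution $q_n$ with $\|q_n(0)-f\|_X<1/n$ and $\int q_n(t)\varphi>n$ for the first $n$ elements $t$ of $E$. For these $t$ and every $\sigma\in\R$, we have $\|q_n(t)\|_{H^\sigma}\ge n/\|\varphi\|_{H^{-\sigma}}$.
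\end{proof}

\end{document}
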